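# Finite-strain Kelvin–Voigt viscoelasticity without strain gradients: global weak solutions for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions, for arbitrary data of finite energy, of the three-dimensional Kelvin–Voigt equations at finite strain with a frame-indifferent viscous stress. The material may be compressible or incompressible, with or without inertia. No strain gradient, stress diffusion or higher-order viscosity is added, and the stored energy needs no convexity. The constitutive law is arbitrary on any compact range of strains. At extreme strains we require Newtonian bounds on the viscosity and shear stresses of at most Hencky growth. As a special case, we obtain global weak solutions of the compressible Navier–Stokes equations with general bounded, nondegenerate, density-dependent and anisotropic viscosity.

## 1. Introduction

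The Kelvin–Voigt model for a deformation $y$ is
$$\kappa\ddot y-\operatorname{Div}\big(DW(\nabla y)+\partial_{\dot F}R(\nabla y,\nabla\dot y)\big)=f,$$
with $\kappa=1$ (dynamics) or $\kappa=0$ (quasistatics). A quadratic dissipation potential can be written as $R=\frac12\det F\;\mathbb V(F)L:L$, where $L=\dot FF^{-1}$. In the deformed configuration the equations become
$$\kappa\big(\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)\big)=\operatorname{div}\big(T(F)+\mathbb V(F)\nabla v\big)+\rho f,\qquad \partial_tF+v\cdot\nabla F=\nabla v\,F.\tag{1}$$
Here $\rho=1/\det F$ and $T=\rho\,DW(F)F^\top$. Frame indifference forces $R$ to depend on $L$ only through $\operatorname{sym}L$. This is the source of the difficulty.

### Previous results

For frame-indifferent solids, global solutions are known in one dimension [MOS] and near equilibrium [PF, LLZ, HL]. Large-data results in higher dimensions give up frame indifference [FD], use measure-valued solutions [De], or add strain gradients [FK, MR, BKS]. Badal et al. [B+] summarized the situation in 2026: "To date, one still needs to resort to energy densities with higher-order spatial gradients in order to prove the existence of weak solutions beyond the one-dimensional framework." The rod theory of Neukamm and Richter [NR], which motivated this work, adds second and third gradients for regularization.

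For the incompressible Hencky solid, Ciampa, Giusteri and Soggiu [CGS] constructed "charted" solutions. Their strain is defined as a weak limit of approximations, and the equation it satisfies was left open. The closest result for fluids is due to Masmoudi [Ma]. It concerns incompressible polymer models with constant viscosity and nonlinear stress relaxation.

System (1) contains the barotropic Navier–Stokes equations. For constant isotropic viscosity, weak solutions were constructed in [Li, FNP], and the preprint [LZ] reaches pressure exponents $\gamma>9/8$. Anisotropy has been treated when it is small [BJ] or when inertia is absent [BB]. Density-dependent viscosities have required special structure, such as the Bresch–Desjardins relation [LX, VY, BVY], constant shear viscosity in two dimensions [VK], or dependence on an averaged density [FMN].

### Method

We consider sequences whose material derivatives stay bounded, and call them *slow*. The orthogonal projection onto slow sequences commutes with Riesz transforms and also with multiplication by $\mathbb V(F_n)$. We can therefore test the momentum balance with the slow part of the velocity fluctuation. This replaces the effective viscous flux identity of [Li] and needs no algebraic structure of $\mathbb V$.

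The resulting inequality closes a Gronwall estimate for the Young measure of $F_n$ along almost every trajectory. Gronwall estimates for defects along the limit flow go back to [Ma], and the use of energy defects for anisotropic viscosity to [BB].

## 2. Results

Let $\Omega\subset\mathbb R^3$ be a bounded domain and $I=(0,t_*)$, with $t_*<\infty$ arbitrary. We place $\overline\Omega$ in a large flat torus $\mathbb T$ and put $Q=I\times\mathbb T$. We write $L^pX=L^p(I;X)$.

In the compressible case let $\mathcal G=GL_+(3)$ and $\mathfrak g=\mathbb R^{3\times3}$. In the incompressible case let $\mathcal G=SL(3)$, and let $\mathfrak g$ be the trace-free matrices. Let $\widehat{\mathcal G}=\mathcal G\cup\{\infty\}$ be the one-point compactification. The state $\infty$ marks points without mass. Outside $\Omega$, velocities are $0$ and the state is $\infty$.

For $\beta\in C^1(\mathcal G)$, define $\partial\beta(F)\in\mathfrak g$ by $\partial\beta(F):L=\frac d{ds}\beta(e^{sL}F)|_{s=0}$ for $L\in\mathfrak g$. Set
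$$\varrho(F)=1/\det F,\qquad E=\varrho W,\qquad T=\varrho\,\partial W,$$
and let all three vanish at $\infty$. We assume the following, with constants $c,C>0$.

- **(A1)** $W\in C^2(\mathcal G)$, $W\ge c(1+\varrho)$, and $|\partial W|+|\partial^2W|\le CW$.
- **(A2)** $|\operatorname{dev}T|^2\le C(1+E)$.
- **(A3)** For $F\in\widehat{\mathcal G}$, $\mathbb V(F)$ is a linear map of $\mathbb R^{3\times3}$ with $|\mathbb V|\le C$ and $\mathbb VL:L\ge c|\operatorname{dev}\operatorname{sym}L|^2$. It is locally Lipschitz on $\mathcal G$.
- **(A4)** If $\det F_j\to\infty$ and $E(F_j)$ is bounded, then $T(F_j)\to0$ and $\mathbb V(F_j)\to\mathbb V(\infty)$.

The derivative bounds in (A1) are stress controls of the type introduced by Ball [Ba]. Condition (A4) is vacuous in the incompressible case, and also if $E(F)\to\infty$ as $\det F\to\infty$.

**Motions.** Given a measurable $F_0:\Omega\to\widehat{\mathcal G}$, let $B=\{F_0\ne\infty\}$ be the body, $\rho_0=\varrho(F_0)$, and $\mu=\rho_0\,dx$. A *motion from $F_0$* is a pair $(u,y)$ such that:

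- $u\in L^2H^1_0(\Omega)$, $\nabla u\in\mathfrak g$, and $y:\overline I\times B\to\overline\Omega$ is Borel;
- $y(t)_\#\mu=\rho(t)\,dz$, where $\rho=0$ outside $\Omega$ and $\sup_t\|\rho(t)\|_{L^2}<\infty$;
- for a.e. $x$ and all $t$, $\;y(t,x)=x+\int_0^tu(s,y(s,x))\,ds$.

Since $\iint\rho|\nabla u|<\infty$, for a.e. $x$ we can solve
$$\dot G=\nabla u(t,y(t,x))\,G,\qquad G(0,x)=F_0(x).$$
Lemma 4 shows that $y(t)$ is injective off a null set and that its approximate gradient satisfies $\nabla y\,F_0=G$. The *strain field* of the motion is defined by $F(t,y(t,x))=G(t,x)$ on $\{\rho>0\}$ and $F=\infty$ elsewhere. It satisfies $\rho=\varrho(F)$ and solves the second equation of (1) in the renormalized sense (5).

**Theorem 1.** *Assume (A1)–(A4). Let $\kappa\in\{0,1\}$, $f\in L^\infty$, and $E(F_0)+\rho_0|v_0|^2\in L^1(\Omega)$. There is a motion $(v,y)$ from $F_0$, with strain field $F$, such that*
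$$\iint\big(T(F)+\mathbb V(F)\nabla v\big):\nabla\phi=\iint\rho f\cdot\phi+\kappa\iint\rho v\cdot(\partial_t\phi+v\cdot\nabla\phi)+\kappa\int\rho_0v_0\cdot\phi(0)\tag{2}$$
*for all $\phi\in C_c^\infty([0,t_*)\times\Omega)$ with $\nabla\phi\in\mathfrak g$. For a.e. $t$,*
$$\int\Big(\frac\kappa2\rho|v|^2+E(F)\Big)(t)+\int_0^t\!\!\int\mathbb V(F)\nabla v:\nabla v\le\int\Big(\frac\kappa2\rho_0|v_0|^2+E(F_0)\Big)+\int_0^t\!\!\int\rho f\cdot v.\tag{3}$$
*If $B=\Omega$ and (A4) is vacuous, then $\rho>0$ a.e. in $I\times\Omega$, so no cavities form.*

The body may be any measurable set, for example a rod. Its complement is then a massless medium of viscosity $\mathbb V(\infty)$.

**Corollary 2 (solids).** *Theorem 1 applies to the following frame-indifferent materials.*

*(a) The incompressible Hencky solid of [CGS], with stress $-p\,\mathrm{Id}+2\eta\operatorname{sym}\nabla v+\alpha\log(FF^\top)$, where $\alpha,\eta>0$.*

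*(b) Any frame-indifferent $W\in C^2(\mathcal G)$ and any $R=\frac12\mathbb D(\mathsf C)\dot{\mathsf C}:\dot{\mathsf C}$, where $\mathsf C=F^\top F$ and $\mathbb D$ is locally Lipschitz and positive definite, after a frame-indifferent modification of the stresses outside an arbitrarily large compact subset of $\mathcal G$.*

**Corollary 3 (fluids).** *Let $\gamma\ge2$ and $0<\epsilon\le1$. Let $\pi\in C^1([0,\infty))$ satisfy*
$$\pi(0)=0,\qquad|\pi'(s)|\le C(s^\epsilon+s^{\gamma-1}),\qquad\pi(s)\ge cs^\gamma-C.$$
*Let $\mathbb V(\rho)$ be continuous on $[0,\infty)$, locally Lipschitz on $(0,\infty)$, and satisfy the bounds in (A3). Then*
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla\pi(\rho)=\operatorname{div}(\mathbb V(\rho)\nabla v)+\rho f,$$
*with $v|_{\partial\Omega}=0$, has a renormalized weak solution satisfying the energy inequality, for all data of finite energy. Vacuum is allowed, and $\pi$ need not be monotone.*

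**Limitations.** Condition (A2) excludes polynomial growth in shear, so the unmodified neo-Hookean energy is not covered. The deformation is approximately differentiable, but we do not prove that it is a Sobolev map. We do not treat traction-free boundaries, uniqueness, or the thin-rod limit of [NR].

## 3. Kinematics

The first lemma follows the methods of [CD, LL].

**Lemma 4.** *For a motion $(u,y)$, the maps $y(t)$ are injective and approximately differentiable off a fixed null set. Moreover $\nabla y\,F_0=G$ and $\rho(t,y)\det G=1$ a.e. Hence*
$$\int_{\{\rho(t)>0\}}h\,dz=\int_Bh(y(t,x))\det G(t,x)\,d\mu\qquad(h\ge0).\tag{4}$$
*Let $\beta\in C^1(\mathcal G)$, extend $\beta$ and $\partial\beta$ by zero at $\infty$, and suppose $\beta(F)$ and $\partial\beta(F)$ are bounded. Then, in distributions on $Q$ and with initial value $\beta(F_0)$,*
$$\partial_t\beta(F)+\operatorname{div}(\beta(F)u)-\beta(F)\operatorname{div}u=\partial\beta(F):\nabla u.\tag{5}$$

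*Proof.* Let $M$ be the maximal operator. An $H^1$ function $h$ satisfies
$$|h(z)-h(z')|\le C|z-z'|\big(M|\nabla h|(z)+M|\nabla h|(z')\big)$$
off a null set. Take smooth $u^j\to u$ in $L^2H^1$, with $u^0=0$, and put
$$g_j(x)=C\int_IM|\nabla(u-u^j)|(t,y(t,x))\,dt.$$
Then $\|g_j\|_{L^1(\mu)}\le C\|\rho\|_{L^2(Q)}\|\nabla(u-u^j)\|_{L^2(Q)}$. For $x,x'$ off a null set, Gronwall's inequality for $d(t)=y(t,x')-y(t,x)$ gives
$$e^{-g_0(x)-g_0(x')}|x-x'|\le|d(t)|\le e^{g_0(x)+g_0(x')}|x-x'|.\tag{6}$$
This proves injectivity. Splitting $u=u^j+(u-u^j)$, we also get
$$\int_I|\dot d-\nabla u(t,y(t,x))d|\,dt\le\|d\|_\infty\big(2g_j(x)+g_j(x')+C_j\|d\|_\infty\big).$$

Pass to a subsequence in $j$ and apply Egorov's theorem. Almost all of $B$ is covered by countably many sets on which $g_0$ is bounded and $g_j\to0$ uniformly. On each such set $y(t)$ is bi-Lipschitz and the last integral is $o(|x-x'|)$. Therefore
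$$d(t)=G(t,x)F_0(x)^{-1}(x'-x)+o(|x'-x|).$$
At density points this is approximate differentiability. The area formula and injectivity give $\rho(t,y)\det\nabla y=\rho_0$, and (4) follows.

For (5), take a test function $\varphi$, differentiate $\varphi(t,y)\beta(G)\det G$ in time, and integrate using (4). ∎

For a.e. $x$, the path $G(\cdot,x)$ stays in a compact subset of $\mathcal G$. By (4), **every function in $L^1(Q)$ is therefore integrable in time along almost every trajectory.**

**Lemma 5.** *Let $(u_n,y_n)$ be motions from $F_{0,n}$, all with body $B$, with strain fields $F_n$ and densities $\rho_n$. Suppose that $F_{0,n}\to F_0\in\mathcal G$ a.e. on $B$, that $\rho_{0,n}\le1+\rho_0$, and that $u_n$ and $\rho_n$ are bounded in $L^2H^1$ and $L^\infty L^2$ respectively. Then the following hold along a subsequence.*

*(a) $u_n\rightharpoonup u$, and $y_n(\cdot,x)\to y(\cdot,x)$ uniformly for a.e. $x$. The pair $(u,y)$ is a motion from $F_0$, and $\rho_n\to\rho$ in $C(\overline I;L^2_{\rm weak})$.*

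*(b) For every $\varepsilon>0$ there is a compact $\mathcal K\subset\mathcal G$ with $\sup_n\iint_{\{F_n\notin\mathcal K\}}\rho_n\le\varepsilon$.*

*(c) $F_n$ generates a Young measure $\nu_{t,z}$ on $\widehat{\mathcal G}$. Write $\langle\cdot\rangle$ for its mean and $\operatorname{Var}$ for its variance. There is $\ell(t,z,A)\in\mathfrak g$ such that*
$$\beta(F_n)\nabla u_n\rightharpoonup\langle\beta\ell\rangle\qquad\text{for all }\beta\in C(\widehat{\mathcal G}).$$
*Moreover $\langle\ell\rangle=\nabla u$, $\langle\varrho\rangle=\rho$, and $\langle|\ell|^2+\varrho^2\rangle\in L^1(Q)$.*

*(d) For a.e. $x\in B$, the probability measures $m_t=\det G(t,x)\,\varrho\,\nu_{t,y(t,x)}$ satisfy, for a.e. $t$,*
$$\int\beta\,dm_t=\beta(F_0(x))+\int_0^t\!\!\int\partial\beta:\ell\,dm_s\,ds\qquad(\beta\in C_c^1(\mathcal G)).\tag{7}$$

*Proof.* (a) We use (6), the bound $\iint\rho_n|u_n|^2\le C$, and Chebyshev's inequality. Outside a set of labels of small measure, $y_n$ is Lipschitz in $x$ and $\frac12$-Hölder in $t$, with constants independent of $n$. After extension, it agrees there with a member of a fixed compact set of continuous maps. Thus $y_n$ is totally bounded for convergence in $\mu$-measure with values in $C(\overline I)$. This gives $y$ and the convergence of $\rho_n$.

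Let $u_n^\delta$ be a spatial mollification. Then $\iint\rho_n|u_n-u_n^\delta|\le C\delta$, and likewise for $(\rho,u)$. For fixed $\delta$ we have $\int_0^tu_n^\delta(s,y_n)\,ds\to\int_0^tu^\delta(s,y)\,ds$. Hence $y$ solves the limiting differential equation.

(b) The function $\Phi(F)=\log(|F|^2+|F^{-1}|^2)$ has compact sublevel sets, and $\partial\Phi$ is bounded. Thus
$$\Phi(G_n(t,x))\le\Phi(F_{0,n}(x))+C\int_I|\nabla u_n(s,y_n)|\,ds.$$
The last term is bounded in $L^1(\rho_{0,n}dx)$, and (b) follows.

(c) Along a subsequence, $\iint\beta(t,z,F_n):\nabla u_n$ converges for every continuous $\beta$. The limit is bounded by $C(\iint\langle|\beta|^2\rangle)^{1/2}$, so the Riesz theorem gives $\ell$. The statements about $\varrho$ follow from (b) and monotone convergence.

(d) Let $h_n$ be $\beta(F_n)$ or $\partial\beta(F_n):\nabla u_n$, and let $h$ be $\beta$ or $\partial\beta:\ell$ accordingly. Since $\beta$ has compact support, $\iint\rho_n|h_n|^2\le C$. So $\rho_{0,n}h_n(t,y_n)$ is equi-integrable on $I\times B$. If $H$ is a weak limit and $\varphi$ is continuous, then
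$$\iint\varphi(t,y)H\,dx\,dt=\lim\iint\varphi\rho_nh_n=\iint\varphi\langle\varrho h\rangle.$$
By injectivity of $y(t)$ and (4), $H=\rho_0\int h\,dm_t$. Now multiply the chain rule for $\beta(G_n(t,x))$ by $\rho_{0,n}$ and pass to the weak limit, for a countable dense set of $\beta$. ∎

## 4. A criterion that excludes oscillations

Fix a smooth, concave, nondecreasing function $\zeta$ with $\zeta(s)=s$ for $s\le1$ and $\zeta$ constant for $s\ge2$. Put $\zeta_N(s)=N\zeta(s/N)$.

**Lemma 6.** *In the setting of Lemma 5, put $Y=\ell-\nabla u$. Assume one of the following.*

*(i) For some $\widetilde T$ that is locally Lipschitz on $\mathcal G$ and bounded $\nu$-a.e. by a constant,*
$$c\langle|Y|^2\rangle\le\operatorname{Var}(\mathbb V\nabla u+\widetilde T)\quad\text{a.e. in }Q.$$

*(ii) $\operatorname{Var}T\in L^1(Q)$, and*
$$c\langle|Y|^2\rangle+\langle(\mathbb V\nabla u+T):Y\rangle\le0\quad\text{a.e. in }Q.\tag{8}$$

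*Then $\nu=\delta_F$ a.e., where $F$ is the strain field of $(u,y)$.*

*Proof.* Where $\rho=0$ we have $\langle\varrho\rangle=0$, so $\nu=\delta_\infty$. It remains to work along the trajectory of a typical label $x$. Constants may depend on $x$. Put
$$L(t)=\nabla u(t,y(t,x)),\qquad q(t)=\langle|Y|^2\rangle^{1/2}.$$
Both belong to $L^2(I)$, and $\langle Y\rangle=0$.

Choose a smooth $\vartheta:\mathbb R^{3\times3}\to[0,1]$ that equals $|X-\mathrm{Id}|^2$ near $\mathrm{Id}$, is positive elsewhere, and equals $1$ for $|X-\mathrm{Id}|\ge\frac12$. Put
$$\vartheta_t(A)=\vartheta(G(t)^{-1}A),\qquad\vartheta_t(\infty)=1,\qquad\Theta(t)=\langle\vartheta_t\rangle.$$
We must show that $\Theta=0$. By the definition of $m_t$,
$$1-\Theta(t)=\int(1-\vartheta_t(A))\det(G(t)^{-1}A)\,dm_t(A).$$
The integrand is absolutely continuous in $t$ with values in $C^1$, and its support stays in a compact set. By (7) and the product rule, $\Theta$ has an absolutely continuous representative with $\Theta(0)=0$, and
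$$\dot\Theta=\big\langle D\vartheta(G^{-1}A)[G^{-1}YA]+\vartheta_t\operatorname{tr}Y\big\rangle\le C\sqrt\Theta\,q.\tag{9}$$

Every bounded function $\beta$ that is locally Lipschitz on $\mathcal G$ satisfies
$$|\beta(A)-\beta(G(t))|^2\le C\vartheta_t(A).\tag{10}$$
In case (i), this gives $q\le C(1+|L|)\sqrt\Theta$. Then (9) and Gronwall's inequality give $\Theta=0$.

In case (ii), work on an interval $[0,t_1]$ on which $\Theta\le\frac12$. The set $\{\vartheta_t<1\}$ has probability at least $\frac12$, and $T$ is bounded on it. Hence
$$\langle|T|^2\rangle\le C(1+\operatorname{Var}T)\in L^1(0,t_1).$$
Choose $\xi\in C_c^\infty(\mathcal G;[0,1])$ equal to $1$ near $G(\overline I)$. Define
$$W^\sharp=(1-\xi)W,\qquad T^\sharp=\varrho\,\partial W^\sharp,\qquad e(t)=\int W^\sharp\,dm_t.$$
Apply (7) to $\beta=\zeta_N(W^\sharp)\,\zeta'(\Phi/j)$. Let $j\to\infty$ and then $N\to\infty$. Both limits are justified because $\langle\varrho|\ell|\rangle$ and $\langle|T^\sharp||\ell|\rangle$ are integrable on $(0,t_1)$. We find that $e$ is absolutely continuous, $e(0)=0$, and
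$$\dot e=\det G\,\big(\langle T^\sharp:Y\rangle+\langle T^\sharp\rangle:L\big).$$

By (A1), and since $\vartheta_t\ge c$ on the support of $\partial\xi$, we have $\langle|T^\sharp|\rangle\le C(e+\Theta)$. Both $\mathbb V$ and $T-T^\sharp$ satisfy (10). Since $\langle Y\rangle=0$, inequality (8) gives
$$\langle T^\sharp:Y\rangle\le-cq^2+C(1+|L|)\sqrt\Theta\,q.$$
Combining these bounds with (9) and Young's inequality,
$$\frac d{dt}(e+\Theta)\le C(1+|L|^2)(e+\Theta).$$
Thus $\Theta=0$ on $[0,t_1]$. By continuity $\Theta$ never reaches $\frac12$, so it vanishes on $I$. ∎

## 5. Slow sequences

We remain in the setting of Lemma 5. Put $r=7/4$, so that $\frac1r=\frac12+\frac1{14}$ and $W^{1,r}\subset L^4$. Define
$$D_nb=\partial_tb+\operatorname{div}(bu_n)-b\operatorname{div}u_n,\qquad[b]_n=\|b\|_{L^\infty L^{14}}+\|D_nb\|_{L^2L^r}.$$
Let $\Delta^{-1}$ be the inverse Laplacian on $\mathbb T$, extended by zero on constants, and let $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$. We use two classical commutator estimates.

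**DiPerna–Lions [DL, Lemma II.1].** For spatial mollifiers $\eta_\delta$,
$$\|D_n(\eta_\delta*b)-\eta_\delta*D_nb\|_{L^2L^r}\le C\|u_n\|_{L^2H^1}\|b\|_{L^\infty L^{14}}.$$
The commutator tends to $0$ in $L^1$ as $\delta\to0$. Consequently $D_n\beta(b)=\nabla\beta(b)\cdot D_nb$ if $b$ is vector valued, $[b]_n<\infty$, and $\beta\in C^1$ has bounded gradient.

**Calderón [Ca]; see also [CM].**
$$\|g\mathcal R_{ij}b-\mathcal R_{ij}(gb)\|_{W^{1,r}}\le C\|g\|_{H^1}\|b\|_{L^{14}}.$$
The periodic case follows from the Euclidean one by localization, because the two kernels differ locally by a smooth function.

We have the identities
$$D_n\partial_j\Delta^{-1}b=\partial_j\Delta^{-1}(D_nb+b\operatorname{div}u_n)+\sum_i\big(u_{n,i}\mathcal R_{ij}b-\mathcal R_{ij}(u_{n,i}b)\big),$$
$$D_n\Delta^{-1}b=\Delta^{-1}(D_nb+b\operatorname{div}u_n)+u_n\cdot\nabla\Delta^{-1}b-\operatorname{div}\Delta^{-1}(u_nb),$$
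and $D_n\partial_ig=\partial_iD_ng-\partial_iu_n\cdot\nabla g$. Let $\chi$ be smooth, and let $g$ be $\chi\Delta^{-1}b$ or $\chi\partial_j\Delta^{-1}b$. The identities give
$$\|g\|_{L^\infty W^{1,14}}+\|D_ng\|_{L^2W^{1,r}}\le C_\chi[b]_n,\qquad[\mathcal R_{ij}b]_n\le C[b]_n.\tag{11}$$

Fix a free ultrafilter on $\mathbb N$ and write $\operatorname{Lim}$ for limits along it. Let $\mathcal H$ be the ultrapower of $L^2(Q)$. This is the Hilbert space of bounded sequences in $L^2(Q)$, modulo those of norm zero, with inner product
$$(a,b)=\operatorname{Lim}\iint a_nb_n.$$
It contains $L^2(Q)$ as the constant sequences. The orthogonal projection $\bar a$ of $a$ onto $L^2(Q)$ is its weak limit along the ultrafilter.

Let $\mathcal A$ consist of the sequences for which $\|b_n\|_\infty+[b_n]_n$ is bounded. Its closure $\mathcal S\subset\mathcal H$ is the space of *slow sequences*. Let $\Pi$ be the orthogonal projection onto $\mathcal S$. Let $\mathcal A_0$ and $\mathcal S_0$ denote the elements with $\bar b=0$. All of this applies componentwise to vectors and matrices. We call an element *bounded* if it has a representative that is bounded in $L^\infty$.

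**Lemma 7.**

*(a) $\mathcal S$ contains $L^2(Q)$ and is stable under Lipschitz functions. The projection $\Pi$ commutes with $\mathcal R_{ij}$ and with multiplication by bounded elements of $\mathcal S$. If $|a|\le k$, then $|\Pi a|\le k$.*

*(b) If $g_n\rightharpoonup0$ in $L^2H^1$, then $\Pi g=0$. If $b\in\mathcal A_0$, then $\int_{\mathbb T}b_n$, $\Delta^{-1}b_n$ and $\nabla\Delta^{-1}b_n$ tend to zero uniformly along the ultrafilter.*

*(c) $\mathcal A_0$ is dense in $\mathcal S_0$. A bounded element of $\mathcal S_0$ has uniformly bounded approximants in $\mathcal A_0$.*

*Proof.* (a) Smooth functions belong to $\mathcal A$. By the chain rule, $\mathcal A$ is an algebra and is stable under $C^1$ functions. By approximation, $\mathcal S$ is stable under Lipschitz functions and under multiplication by its bounded elements.

If $b\in\mathcal A$, then smooth truncations of $\mathcal R_{ij}b$ lie in $\mathcal A$ by (11). They converge to $\mathcal R_{ij}b$ in $\mathcal H$ because of the $L^{14}$ bound. So $\mathcal R_{ij}\mathcal S\subset\mathcal S$. A bounded self-adjoint operator that preserves $\mathcal S$ commutes with $\Pi$.

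If $|a|\le k$, the truncation of $\Pi a$ at $\pm k$ lies in $\mathcal S$ and is no farther from $a$. It therefore equals $\Pi a$.

(b) For $b\in\mathcal A$, the derivatives $\partial_tb_n$ are bounded in $L^2H^{-1}$. Hence $b_n$ is precompact in $C(\overline I;H^{-1})$. This gives $(b,g)=0$. The uniform convergence follows by interpolation with the $W^{1,14}$ bounds.

(c) Let $b\in\mathcal A$. By the compactness just proved, $\operatorname{Lim}\|\eta_\delta*b_n-\bar b\|_2=\|\eta_\delta*\bar b-\bar b\|_2$ for each $\delta$. Choose $\delta_n$ to minimize $\|\eta_\delta*b_n-\bar b\|_2$ over small $\delta$, up to an error $1/n$. Then $b_n-\eta_{\delta_n}*b_n$ equals $b-\bar b$ in $\mathcal H$. It lies in $\mathcal A_0$ by the DiPerna–Lions estimate. Apply this to approximants of $a\in\mathcal S_0$, truncating them first if $a$ is bounded. ∎

Elements of $\mathcal S$ are limits of bounded elements, so they do not see concentrations. Precisely, if $a^j$ is a norm-bounded family in $\mathcal H$, then
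$$\lim_{j\to\infty}\operatorname{Lim}\|a_n^j\|_{L^1}=0\quad\Longrightarrow\quad(a^j,b)\to0\ \text{ for all }b\in\mathcal S.\tag{12}$$

**Functions of the strain.** We say that a bounded sequence $b_n$ *represents* a function $\beta$ on $\widehat{\mathcal G}$ if there are uniformly bounded $\beta^j\in C(\widehat{\mathcal G})$ with $\beta^j\to\beta$ pointwise and
$$\lim_j\limsup_n\|b_n-\beta^j(F_n)\|_2=0.$$
Products represent products. By (5), $\beta(F_n)\in\mathcal A$ for $\beta\in C_c^1(\mathcal G)$. Hence a representing sequence satisfies
$$b\in\mathcal S,\qquad b_n\rightharpoonup\langle\beta\rangle,\qquad b_n\nabla u_n\rightharpoonup\langle\beta\ell\rangle.\tag{13}$$
If $\nu=\delta_F$, then $b_n\to\beta(F)$ strongly in $L^2$. For bounded $\beta$ that are continuous on $\mathcal G$, we always take $\beta^j=\xi_j\beta+(1-\xi_j)\beta(\infty)$, with cutoffs $\xi_j\in C_c(\mathcal G)$ exhausting $\mathcal G$.

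**Slow gradients.** For scalar $a$ and vector $b$, put
$$\Gamma(a,b)=\nabla\big(\nabla\Delta^{-1}a+\operatorname{curl}\Delta^{-1}b\big).$$

**Lemma 8.** *Let $v_n\rightharpoonup v$ in $L^2H^1$. Put $Z=(\nabla v_n-\nabla v)$ and $\Lambda=\Pi Z$.*

*(a) For smooth $\psi$, we have $\psi\Lambda=\Gamma(a,b)$ with $a=\psi\operatorname{tr}\Lambda$ and $a,b\in\mathcal S_0$. Both $X=\psi\Lambda$ and $X=Z-\Lambda$ satisfy $(\mathbb V(F_n)X,X)\ge c\|X\|^2$.*

*(b) For $a,b\in\mathcal A_0$ and smooth $\chi$, put*
$$\phi_n=\nabla(\chi\Delta^{-1}a_n)+\operatorname{curl}(\chi\Delta^{-1}b_n).\tag{14}$$
*Along the ultrafilter, $\phi_n$, $\;\nabla\phi_n-\chi\Gamma(a_n,b_n)$ and $\operatorname{div}\phi_n-\chi a_n$ tend to zero uniformly, and $D_n\phi_n\rightharpoonup0$ in $L^2W^{1,r}$. If $a_n=0$, then $\operatorname{div}\phi_n=0$.*

*Proof.* (a) Every periodic field $g$ satisfies $\nabla g=\Gamma(\operatorname{div}g,-\operatorname{curl}g)$. Take $g_n=\psi(v_n-v)$ and apply $\Pi$. By Lemma 7, $\Pi$ commutes with $\Gamma$ and $\Pi\nabla g=\psi\Lambda$. Thus both choices of $X$ are sequences of gradients. Coercivity follows from (A3) and Korn's inequality $\|\nabla g\|_2^2\le2\|\operatorname{dev}\operatorname{sym}\nabla g\|_2^2$.

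(b) The uniform convergences follow from Lemma 7(b). The sequence $D_n\phi_n$ is bounded in $L^2W^{1,r}$ by (11). It tends to zero in distributions because $\phi_n\to0$ uniformly. ∎

## 6. An approximate problem

We bound the divergence of the velocity, as in [FLM], and relax the inertia, in the spirit of [BKS].

Fix $k\in\mathbb N$. Let $\Omega_k\Subset\Omega$ be smooth domains exhausting $\Omega$. Put $d_k=k$ in the compressible case and $d_k=0$ in the incompressible case. Let
$$B_k=\{x\in B:\ |F_0|+|F_0^{-1}|+|v_0|\le k\},\qquad v_{0,k}=v_01_{B_k}.$$
Let $F_{0,k}=\mathrm{Id}$ on $B\setminus B_k$ and $F_{0,k}=F_0$ elsewhere. Every motion from $F_{0,k}$ with $|\operatorname{div}u|\le d_k$ satisfies
$$\rho\in\{0\}\cup[1/M_k,M_k],\qquad M_k=k^3e^{kt_*}.\tag{15}$$

Put $W_k=\zeta_{kM_k}(W)$, $E_k=\varrho W_k$ and $T_k=\varrho\,\partial W_k$. Wherever $\zeta'_{kM_k}(W)\ne0$, we have $W\le2W_k$ and $W\le2kM_k$. Hence, on $\{\varrho\le M_k\}$, $W_k$ satisfies (A1) and (A2) with constants independent of $k$. For fixed $k$, the functions $E_k$ and $T_k$ are bounded on that set.

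For such a motion, define the relaxed velocity $w$ by $w=0$ on $\{\rho=0\}$ and
$$w(t,y(t,x))=e^{-kt}v_{0,k}(x)+k\int_0^te^{-k(t-s)}\dot y(s,x)\,ds.$$
Integration by parts shows that $|w|\le C_k$, and that $w(t,y)$ is continuous under uniform convergence of trajectories. Also
$$\partial_t(\rho w)+\operatorname{div}(\rho w\otimes u)=k\rho(u-w).\tag{16}$$

**Proposition 9.** *There are a motion $(v,y)$ from $F_{0,k}$, with $v\in L^\infty H^1_0(\Omega_k)$, and a function $\lambda\in L^\infty L^2(\Omega_k)$ such that, in $I\times\Omega_k$,*
$$\kappa k\rho(v-w)-\operatorname{div}\big(\mathbb V(F)\nabla v+T_k(F)+\lambda\,\mathrm{Id}\big)=\rho f,\qquad|\operatorname{div}v|\le d_k,\qquad\lambda\operatorname{div}v=d_k|\lambda|.\tag{17}$$

*Proof.* **Step 1: a delayed scheme.** Let $\omega_n$ be a smooth space-time probability density supported in $\{1/n\le t\le2/n,\ |z|\le1/n\}$, with $n$ large. Set $v_n=0$ for $t<0$ and $u_n=\omega_n*v_n$.

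Suppose $v_n$ is known up to time $j/n$. Then the smooth field $u_n$ is known up to time $(j+1)/n$, and so are its flow $y_n$ and the fields $F_n,\rho_n,w_n$. For each such time define
$$\mathcal L(v;\phi)=\int_{\Omega_k}\big(\mathbb V(F_n)\nabla v+T_k(F_n)\big):\nabla\phi+\rho_n\big(\kappa k(v-w_n)-f\big)\cdot\phi.$$
Consider the convex set of $\phi\in H^1_0(\Omega_k)$ with $|\operatorname{div}\phi|\le d_k$. By the Lions–Stampacchia theorem, it contains a unique $v_n(t)$ with $\mathcal L(v_n;\phi-v_n)\ge0$ for all $\phi$ in the set. This solution depends measurably on $t$. Taking $\phi=0$ gives $\|v_n(t)\|_{H^1}\le C_k$.

The functional $\mathcal L(v_n;\cdot)$ vanishes on solenoidal fields. The divergence maps $H^1_0(\Omega_k)$ onto the mean-zero functions in $L^2(\Omega_k)$. Hence $\mathcal L(v_n;\phi)=-\int\lambda_n\operatorname{div}\phi$. We normalize $\lambda_n$ to have median zero, so that $\|\lambda_n\|_2\le C_k$.

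Choose $\phi$ with $\operatorname{div}\phi=d_k\operatorname{sign}\lambda_n$, using a value in $[-d_k,d_k]$ on $\{\lambda_n=0\}$ that makes the mean zero. The variational inequality then gives $\lambda_n\operatorname{div}v_n=d_k|\lambda_n|$ a.e. Extend $\lambda_n$ by zero.

**Step 2: the limit $n\to\infty$.** Apply Lemma 5 to $(u_n,y_n)$. The sequences $u_n$ and $v_n$ have the same weak limit $v$. By (15) and Lemma 5(b), the sets $\{F_n\in\mathcal G\setminus\mathcal K\}$ have uniformly small volume for large $\mathcal K$. So $\mathbb V_n=\mathbb V(F_n)$ and $T_k(F_n)$ represent $\mathbb V$ and $T_k$, where we cut off $T_k$ outside $\{\varrho\le M_k\}$. Put
$$S_n=\mathbb V_n\nabla v+T_k(F_n),\qquad\Sigma_n=S_n+\mathbb V_nZ_n+\lambda_n\mathrm{Id}.$$
Then $S\in\mathcal S$. Let $Z$ and $\Lambda$ be as in Lemma 8, and put $Z^\perp=Z-\Lambda$.

Test the equation with (14), for $\chi\in C_c^\infty(I\times\Omega_k)$. This gives $(\chi\Sigma,\Gamma(a,b))=0$ for $a,b\in\mathcal A_0$, and by density for $a,b\in\mathcal S_0$. Use Lemma 8(a) and let $\chi\to1_{I\times\Omega_k}$. Since $\Lambda=1_{\Omega_k}\Lambda$, (12) gives
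$$(\Sigma,\psi\Lambda)=0\quad\text{for all smooth }\psi.$$

Next, test the equation with $v_n-v$. By the continuity equation and (16), $\rho_n$ and $\rho_nw_n$ lie in $\mathcal A$. Lemma 7(b) therefore gives
$$(\Sigma,Z)=-\kappa k\operatorname{Lim}\iint\rho_n|v_n-v|^2\le0.$$
For smooth $0\le\psi\le1$, put $X=Z^\perp+\psi^2\Lambda$. The last two displays give $(\Sigma,X)\le0$. Moreover
$$\operatorname{tr}X=\operatorname{div}v_n-\big[\psi^2\operatorname{div}v+(1-\psi^2)\,\Pi\operatorname{div}v_n\big].$$
The bracket is bounded by $d_k$, by Lemma 7(a). Hence $(\lambda,\operatorname{tr}X)\ge0$. Since $\Pi$ commutes with $\mathbb V_n$, the mixed terms vanish, and we obtain
$$(\mathbb V_nZ^\perp,Z^\perp)+(\mathbb V_n\psi\Lambda,\psi\Lambda)+(\psi(S-\bar S),\psi\Lambda)\le0.$$

Taking $\psi=0$ gives $Z^\perp=0$. For general $\psi$ we then get
$$\iint\psi^2\langle|Y|^2\rangle\le\operatorname{Lim}\|\psi\nabla(u_n-v)\|_2^2\le\|\psi Z\|^2\le C\iint\psi^2\operatorname{Var}(\mathbb V\nabla v+T_k).$$
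The first inequality follows from the definition of $\ell$ by duality. The second is Jensen's inequality for $\omega_n$.

Lemma 6(i) now gives $\nu=\delta_F$. The last display then gives $Z=0$, so $\nabla v_n\to\nabla v$ strongly along a subsequence. Also $\rho_nw_n\rightharpoonup\rho w$. Thus the equation passes to the limit. A weak limit $\lambda$ satisfies $\iint\lambda\operatorname{div}v\ge d_k\iint|\lambda|$, which proves the last relation in (17). ∎

## 7. Proof of Theorem 1

Let $(v_n,y_n)$, $F_n$, $w_n$, $\lambda_n$ be given by Proposition 9 with $k=n$. From now on $u_n=v_n$. We abbreviate $E_n(F_n)$, $T_n(F_n)$ and $\mathbb V(F_n)$ by $E_n$, $T_n$ and $\mathbb V_n$. Put
$$p_n=\tfrac13\operatorname{tr}T_n,\qquad p=\tfrac13\operatorname{tr}T,\qquad\Sigma_n'=\mathbb V_n\nabla v_n+\operatorname{dev}T_n.$$
In the incompressible case $p_n=0$. In that case we take $a_n=0$ in all test fields and omit Steps 3 and 5.

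**Step 1: bounds.** Test (17) with $v_n$, and use the chain rule along trajectories for $W_n(G_n)$ and $|w_n|^2$. This gives
$$\frac d{dt}\int\Big(\frac\kappa2\rho_n|w_n|^2+E_n\Big)+\int\Big(\mathbb V_n\nabla v_n:\nabla v_n+\kappa n\rho_n|v_n-w_n|^2+d_n|\lambda_n|\Big)=\int\rho_nf\cdot v_n.\tag{18}$$
The initial energy exceeds that in (3) by at most $W(\mathrm{Id})|B\setminus B_n|$, which tends to $0$. Since $E_n\ge c\rho_n^2$, the inequalities of Korn and Gronwall give the following uniform bounds:

- $v_n$ in $L^2H^1$, $\rho_n$ in $L^\infty L^2$, and $\kappa\rho_nw_n$ in $L^\infty L^{4/3}$;
- $E_n$ and $p_n$ in $L^\infty L^1$;
- $\Sigma_n'$ in $L^2(Q)$, by (A2).

Moreover $\kappa\sqrt{\rho_n}(v_n-w_n)\to0$ in $L^2$. In the compressible case, $\lambda_n\to0$ in $L^1$. Apply Lemma 5 and call the limit motion $(v,y)$.

We claim that $\mathbb V_n$ represents $\mathbb V$, and that $g(T_n)$ represents $g\circ T$ for every bounded Lipschitz $g$. Let $\beta$ be $\mathbb V$ or $g\circ T$, and let $\varepsilon>0$.

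- Choose $M$ so that $|\{E_n>M\}|\le\varepsilon$. For $n>M$, (15) shows that $E_n=E(F_n)$ and $T_n=T(F_n)$ off this set.
- By (A4), choose $\delta>0$ so that $|\beta-\beta(\infty)|\le\varepsilon$ on $\{E\le M,\ \varrho\le\delta\}$.
- By Lemma 5(b), choose a compact $\mathcal K$ so that $|\{F_n\notin\mathcal K,\ \rho_n>\delta\}|\le\varepsilon$.

These three choices prove the claim.

Equations (16) and (17) give
$$\iint\Sigma_n':\nabla\phi+(p_n+\lambda_n)\operatorname{div}\phi=\iint\rho_n(\kappa w_n\cdot D_n\phi+f\cdot\phi)\tag{19}$$
for smooth $\phi$ with compact support in $I\times\Omega_n$. For fixed $n$, $\rho_nw_n$ is bounded, so (19) extends to such $\phi$ of class $H^1(Q)$. By (11), this includes the fields (14).

**Step 2: inertia.** Let $\kappa=1$. Let $V$ be the $H^1$-closure of the fields $\phi\in C_c^\infty(\Omega)$ with $\nabla\phi\in\mathfrak g$. The momenta $\rho_nw_n(t)$ lie in a fixed compact subset of $V^*$. By (19), their pairing with each such $\phi$ is bounded in $W^{1,1}(I)$. Hence $\rho_nw_n$ is precompact in $L^2V^*$.

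By Lemma 5(a), $\rho_nv_n\rightharpoonup\rho v$, and $\rho_nw_n$ has the same limit. Pairing with $v_n\in L^2V$ gives $\iint\rho_n|v_n|^2\to\iint\rho|v|^2$. Expanding the square, we conclude that
$$\iint\rho_n\big(|v_n-v|^2+|w_n-v|^2\big)\to0.\tag{20}$$
In particular $\rho_nw_n\otimes v_n\rightharpoonup\rho v\otimes v$.

**Step 3: $p_n$ is locally equi-integrable in $I\times\Omega$.** Let $\sigma$ be smooth, odd and nondecreasing, with $\sigma=0$ on $[0,1]$ and $\sigma=1$ on $[2,\infty)$. For $K\ge1$ put
$$a_n=\sigma(E_n/K)\,\sigma\big(p_nE_n^{-27/28}\big),$$
with $a_n=0$ where $E_n=0$. By (A1) and (5),
$$|a_n|\le1_{\{E_n>K\}},\qquad|D_na_n|\le CE_n^{1/28}1_{\{E_n>K\}}|\nabla v_n|.$$
Hölder's inequality gives $[a_n]_n\le CK^{-1/28}$.

Insert $\phi=\nabla(\chi\Delta^{-1}a_n)$ into (19), with $0\le\chi\in C_c^\infty(I\times\Omega)$. We have $\|\operatorname{div}\phi-\chi a_n\|_\infty\le C_\chi[a_n]_n$. Together with (11) and Step 1, this yields
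$$\limsup_n\iint\chi p_na_n\le C_\chi K^{-1/28}.$$
Since $p_na_n\ge0$ and $|p_n|\le p_na_n+2E_n^{27/28}+CK$, the assertion follows.

**Step 4: testing with slow fields.** Let $\chi\in C_c^\infty(I\times\Omega;[0,1])$ and $a,b\in\mathcal A_0$. Insert (14) into (19).

The inertial term tends to zero. Indeed, $D_n\phi_n$ is bounded in $L^2L^4$, so by (20) we may replace $w_n$ by $v$. Up to an arbitrarily small error, we may then replace $v$ by a smooth field. Finally, $\rho_n\to\rho$ strongly in $C(\overline I;(W^{1,r})^*)$, while $D_n\phi_n\rightharpoonup0$ in $L^2W^{1,r}$.

The term containing $\lambda_n$ tends to zero because $\operatorname{div}\phi_n$ is bounded, or vanishes in the incompressible case. We obtain
$$(\chi\Sigma',\Gamma(a,b))+\operatorname{Lim}\iint\chi p_na_n=0.\tag{21}$$
By Lemma 7(c) and Step 3, this extends to all $b\in\mathcal S_0$ and all bounded $a\in\mathcal S_0$.

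**Step 5: pressure fluctuations are square integrable.** Let a superscript $K$ denote truncation at $\pm K$. Put $P^K=(p_n^K-\langle p^K\rangle)\in\mathcal S_0$. By Step 3, the last term of (21) equals $\lim_{K'\to\infty}(\chi P^{K'},a)$.

For $K'\ge K$, both $p^K$ and $p^{K'}-p^K$ are nondecreasing functions of $p$. Their covariance under $\nu$ is therefore nonnegative. By (13),
$$(\chi P^{K'},\chi P^K)\ge\|\chi P^K\|^2,\qquad\|P^{K'}-P^K\|^2\le\|P^{K'}\|^2-\|P^K\|^2.$$
Take $a=\chi P^K$ and $b=0$ in (21). The first inequality gives $\|\chi P^K\|\le C$, with $C$ independent of $\chi$ and $K$.

Since $\|\chi P^K\|^2=\iint\chi^2\operatorname{Var}p^K$, monotone convergence gives $\operatorname{Var}p\in L^1(Q)$. The second inequality shows that $P^K$ converges in $\mathcal H$ to some $P$. By density,
$$(\chi\Sigma',\Gamma(a,b))+(\chi P,a)=0\qquad\text{for all }a,b\in\mathcal S_0.\tag{22}$$
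In the incompressible case, (22) holds with $a=0$ and $P=0$.

**Step 6: strong convergence of the strain.** By (13), truncation and the $L^2$ bound on $\operatorname{dev}T_n$, we have $\langle|\operatorname{dev}T|^2\rangle\in L^1(Q)$. Hence $\operatorname{Var}T\in L^1(Q)$.

By Lemma 8(a), we may choose $\Gamma(a,b)=\chi\Lambda$ and $a=\chi\operatorname{tr}\Lambda$ in (22). Since $\Pi$ commutes with $\mathbb V_n$, this gives
$$(\mathbb V_n\chi\Lambda,\chi\Lambda)+\big(\mathbb V_n\nabla v+\operatorname{dev}T_n+P\,\mathrm{Id},\ \chi^2\Lambda\big)=0.\tag{23}$$

When $\Lambda$ is paired with a slow sequence, it may be replaced by $Z$. If that sequence represents a function of the strain, the pairing is then computed by (13). Apply this to $\mathbb V_n$, to $P^K$, and to componentwise truncations of $\operatorname{dev}T_n$. Remove the truncations using $P^K\to P$, (12), $\langle Y\rangle=0$ and $\operatorname{Var}T\in L^1$. The second term of (23) becomes
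$$\iint\chi^2\langle(\mathbb V\nabla v+T):Y\rangle.$$

For continuous $\beta$ on $\overline Q\times\widehat{\mathcal G}$, the sequence $\beta(t,z,F_n)$ is slow, by the Stone–Weierstrass theorem. Hence
$$\iint\chi\langle\beta:Y\rangle=(\beta(\cdot,F_n),\chi\Lambda)\le\Big(\iint\langle|\beta|^2\rangle\Big)^{1/2}\|\chi\Lambda\|.$$
By duality, $\iint\chi^2\langle|Y|^2\rangle\le\|\chi\Lambda\|^2$. Lemma 8(a) and (23) now give
$$\iint\chi^2\Big(c\langle|Y|^2\rangle+\langle(\mathbb V\nabla v+T):Y\rangle\Big)\le0.$$
Since $\chi$ is arbitrary, (8) holds in $I\times\Omega$. It holds trivially outside, where $Y=0$. Lemma 6(ii) gives $\nu=\delta_F$.

**Step 7: conclusion.** It follows that $\mathbb V_n\to\mathbb V(F)$, $T_n\to T(F)$ and $\rho_n\to\rho$ in measure. By Step 3 and (A2), $T_n\to T(F)$ in $L^1_{\rm loc}(I\times\Omega)$. The $L^\infty L^1$ bound extends this convergence up to $t=0$. Together with Step 2, we can pass to the limit in (16) and (17), including the initial momentum. This proves (2).

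On $\{F\ne\infty\}$ we have $E_n\to E(F)$ in measure. Integrate (18) in time. Fatou's lemma, (20), and weak lower semicontinuity of the dissipation then give (3).

Finally, suppose $B=\Omega$ and (A4) is vacuous. The smooth flows in Proposition 9 map $\Omega$ onto itself, so $\rho_n\ge1/M_n$ in $\Omega$. For each $M$ there is $\delta>0$ such that $\varrho\ge\delta$ on $\mathcal G\cap\{E\le M\}$. For $n>M$, we thus have $\rho_n\ge\delta$ outside a subset of $I\times\Omega$ of measure at most $C/M$. Hence $\rho>0$ a.e. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* Put $H=\log(FF^\top)$. Then $\partial|H|^2=4H$. In an eigenbasis of $FF^\top$, with eigenvalues $b_i$, the derivative of $H$ in the direction $L$ has entries
$$\frac{\log b_i-\log b_j}{b_i-b_j}\,(L_{ij}b_j+b_iL_{ji}),$$
where the quotient is $1/b_i$ if $b_i=b_j$. Since $s\coth(s/2)\le2+|s|$, we get $|\partial H|\le C(1+|H|)$. Thus $W_*=1+\frac\alpha4|H|^2$ satisfies (A1) and (A2) on $SL(3)$, with $T=\alpha H$. This proves (a).

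In the compressible case, put $J=\det F$ and
$$W_*=\tfrac\alpha4\,\theta(J)|H|^2+J^2+2/J.$$
Here $\theta$ is smooth and positive, proportional to $J$ near $0$, and equal to $1$ above an arbitrarily small threshold. Then (A1) holds. Condition (A2) holds because $\varrho\theta$ is bounded. Condition (A4) is vacuous because $E\ge J$.

For (b), the identity $\dot{\mathsf C}=2F^\top(\operatorname{sym}L)F$ shows that $R$ defines a viscosity $\mathbb V$ satisfying the bounds of (A3) on compact sets. Take a cutoff $\xi\in C_c^\infty(\mathcal G;[0,1])$ that is invariant under left multiplication by rotations and equals $1$ on the given compact set. Replace $W$ by $\xi(W+C_0)+(1-\xi)W_*$, with $C_0$ large. Replace $\mathbb V$ by $\xi\mathbb V+(1-\xi)\operatorname{sym}$. The new law satisfies (A1)–(A4). ∎

*Proof of Corollary 3.* Take $F_0=\rho_0^{-1/3}\mathrm{Id}$, with $F_0=\infty$ on the vacuum, and
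$$W=C_0+\int_0^{\varrho}\pi(s)s^{-2}\,ds.$$
For large $C_0$, we have $W\ge c(1+\varrho^{\gamma-1})$ and $|\partial W|+|\partial^2W|\le C(1+\varrho^{\gamma-1})$. Also $T=-\pi(\varrho)\,\mathrm{Id}$. So (A1)–(A4) hold. The continuity equation follows from $\rho\,dz=y_\#\mu$. Its renormalized form is (5) with $\beta=b(\varrho)-b(0)$, where $b\in C^1$ and $b'$ has compact support. The constant $C_0$ drops out of (3) by conservation of mass. ∎
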